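\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rank}{\mathsf{rank}}
\newcommand{\slack}{\mathsf{slack}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Breaking the $n\sqrt{r}$ Barrier for Matroid Intersection\\ Under Rank Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the matroid intersection problem, we look for a largest set that is
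independent in two given matroids on $n$ elements. We give a randomized exact
algorithm that makes $\tO(nr^{22/45})=\tO(nr^{1/2-1/90})$ rank queries, where
$r$ is the size of the optimum. This is the first polynomial improvement on the
$\tO(n\sqrt r)$ bound of Chakrabarty, Lee, Sidford, Singla, and Wong [FOCS'19],
which is the matroid analogue of the Hopcroft--Karp bound for bipartite
matching. In particular, $O(n^{1.49})$ rank queries always suffice. Our main
tool is a cutting-plane method that builds its cuts from small, independent
modifications of randomly perturbed greedy bases.
\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph{Matroid Intersection.}
Let $\cM_1=(V,\cI_1)$ and $\cM_2=(V,\cI_2)$ be matroids on a common ground set
of $n$ elements. The \emph{matroid intersection} problem asks for a set in
$\cI_1\cap\cI_2$ of the largest possible size, which we denote by $r$. Its
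special cases include bipartite matching, arborescences, and packing spanning
trees. Determining how many queries it requires is a basic question in
combinatorial optimization.

\paragraph{Oracle Model.}
A general matroid has no short description, so it is accessed through an
oracle. An \emph{independence query} asks whether a set is independent. A
\emph{rank query} asks for the size of a largest independent subset of a set.
We work with rank queries, and we measure only their number. Computation that
makes no query is free.

\paragraph{Prior Work.}
The augmenting-path algorithms of Edmonds~\cite{edmonds} and
Lawler~\cite{lawler} make polynomially many independence queries.
Cunningham~\cite{cunningham} reduced the number to $O(nr^{3/2})$ by adapting
the phases of Hopcroft and Karp~\cite{hk}. Lee, Sidford, and Wong~\cite{lsw}
obtained $\tO(nr)$ rank queries with a cutting-plane method.\footnote{Throughout,
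$\tO(\cdot)$ hides factors polylogarithmic in $n$.} Chakrabarty, Lee, Sidford,
Singla, and Wong~\cite{clssw} and Nguyen~\cite{nguyen} found that exchanges can
be located by binary search. This gave $\tO(nr)$ independence queries and,
in~\cite{clssw}, $\tO(n\sqrt r)$ rank queries.

Later work improved the bounds for other variants. For independence queries,
Blikstad, van den Brand, Mukhopadhyay, and Nanongkai~\cite{bbmn} gave a
subquadratic algorithm, and Blikstad~\cite{blikstad} reached $\tO(nr^{3/4})$.
For integer weights bounded by $W$, Tu~\cite{tu} obtained $\tO(nr^{3/4}\log W)$
rank queries, and Ene and Nguyen~\cite{en} obtained $\tO(nr\log W)$
independence queries. Auction algorithms give $(1-\epsilon)$-approximations
with nearly linear query complexity for fixed $\epsilon$~\cite{bt,huangk}.
Blikstad, Mukhopadhyay, Nanongkai, and Tu~\cite{bmnt} matched the
$\tO(n\sqrt r)$ bound with a more restrictive dynamic oracle. They also proved
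that deterministic algorithms need $\Omega(n\log n)$ independence queries.

None of these results improves on $\tO(n\sqrt r)$ for the exact problem. That
bound reflects the Hopcroft--Karp trade-off: it takes $\tO(nr/\Delta)$ rank
queries to come within $\Delta$ elements of the optimum, and $\tO(n\Delta)$
more to finish. For bipartite matching, continuous optimization has overcome
this trade-off both in running time~\cite{madry,cklpps} and in query
complexity~\cite{bbemn}. Those methods use the compact linear program for
matching, whereas a matroid polytope can have exponentially many facets. This
obstacle is discussed in~\cite{bmnt}.

\paragraph{Our Result.}
We show that $n\sqrt r$ is not the query complexity of matroid intersection.
The precise statement is Theorem~\ref{thm:formal} in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:result}
There is a randomized algorithm that solves matroid intersection exactly with
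$\tO(nr^{22/45})$ rank queries.
\end{theorem}

Although the problem is unweighted, we start from the weight-splitting view of
the weighted problem~\cite{frank,si,tu}. We keep one basis for each matroid and
use prices to bring the two together. The algorithm has three ingredients.

First, we average the dual objective over many randomly perturbed copies.
Whatever the prices are, few elements are then close to being exchanged. When a
change of prices lowers the objective, the optimal bases therefore change
little, and rank queries find each change at logarithmic cost.

Second, we look for such price changes with a cutting-plane method. A cut is
normally a whole greedy basis, which costs about $n$ queries. However, an
optimal basis can be modified independently in disjoint intervals of weights.
One local modification is cheap to find, and it can be combined with those
already found in other intervals. We keep a log-concave distribution over
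directions and examine its mean. Either the objective drops in that direction,
or a random local modification is expected to remove substantial mass from the
distribution.

Third, once almost all the mass is gone, the stored modifications yield a
nearly feasible fractional solution. We write it as the average of a slowly
changing sequence of bases and round it along Euler tours.

Several of these ideas have well-known ancestors. Smoothing by perturbation is
used in~\cite{kv,dbw}. Descent is combined with cutting planes in~\cite{bl}.
Updating one summand of a decomposable objective at a time is the basis of
dual coordinate ascent~\cite{sz} and of the cutting-plane method of Dong,
Jiang, Lee, Padmanabhan, and Ye~\cite{dong}. In those works the decomposition
is part of the input, while we have to create one. Our rounding combines
Gabow's Euler partitions~\cite{gabow} with the merging step of swap
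rounding~\cite{cvz}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $[R]=\{1,\dots,R\}$ and $a_+=\max(a,0)$. The symmetric difference of
$S$ and $S'$ is $S\oplus S'$. For a vector $w$ and a set $S$, let
$w(S)=\sum_{e\in S}w(e)$.

\paragraph{Matroid.}
Let $\cM$ be a matroid on a set $E$ of $O(n)$ elements. A basis is
\emph{$w$-maximum} if it maximizes $w(B)$ over all bases $B$. We use the
following standard facts (see~\cite[Chapters 39 and 40]{schrijver}).
\begin{description}
\item[F1.] For bases $B$ and $B'$, the set $B\oplus B'$ can be partitioned into
pairs $(f,e)$ such that $f\in B$, $e\in B'$, and $B-f+e$ is a basis. We call
them \emph{exchange pairs from $B$ to $B'$}.
\item[F2.] The greedy basis for an ordering of $E$ contains exactly $\rank(S)$
elements of each prefix $S$. A $w$-maximum basis is also $\omega$-maximum
whenever $\omega(e)$ is a nondecreasing function of $w(e)$. If a set agrees, on
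each level set of $\omega$, with some $\omega$-maximum basis, then it is itself
an $\omega$-maximum basis.
\item[F3.] Moving one element in the ordering changes the greedy basis by at
most one exchange, and that exchange involves the moved element. Likewise, if
the weight of one element changes, then a maximum basis is restored by at most
one exchange involving that element.
\end{description}
The \emph{slack} of an element $e$ is
\[
 \slack_w(e)=\Bigl|\max_{B\ni e}w(B)-\max_{B\not\ni e}w(B)\Bigr|,
\]
which is infinite for loops and coloops. Let $B$ be $w$-maximum. By F1,
$\slack_w(e)$ is the least weight lost by a single exchange of $B$ that
involves $e$. Hence every basis $B'$ satisfies
\begin{equation}\label{eq:slack}
 \sum_{e\in B\oplus B'}\slack_w(e)\le 2\bigl(w(B)-w(B')\bigr).
\end{equation}

\paragraph{Matroid Algorithms.}
We need two known results.

\begin{lemma}[\cite{clssw,nguyen}; see also~\cite{tu}]\label{lem:search}
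Given a basis $B$, an element $e$, and an ordered set $S\subseteq E-e$, we can
find the first $e'\in S$ such that $B\oplus\{e,e'\}$ is a basis, or report that
there is none, with $O(\log n)$ rank queries.
\end{lemma}

\begin{lemma}[\cite{clssw}]\label{lem:known}
A common independent set of size at least $(1-\epsilon)r$ can be found with
$O(n\epsilon^{-1}\log n)$ rank queries. Given a common independent set, we can
find a larger one, or certify that it is optimal, with $O(n\log n)$ rank
queries.
\end{lemma}

Rank queries also give local access to a greedy basis that we have not
computed.

\begin{lemma}\label{lem:local}
Let $B$ be a known basis and let $w'\in\mathbb Z^E$. Let $B'$ be the greedy
basis for decreasing $w'$, with ties broken first in favor of $B$ and then by a
fixed order. For an interval $J$ of integers, let
$X=\{e\in B\oplus B':w'(e)\in J\}$. Then $O(|J|)$ rank queries determine $|X|$,
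and $O(|X|\log n)$ further queries determine $X$. If $J$ contains every weight,
then $O(|J|)$ queries determine $w'(B')$.
\end{lemma}

\begin{proof}
By F2, two queries count the elements of $B'$ in any interval of the ordering.
The elements of a given weight form two such intervals, one inside $B$ and one
disjoint from $B$. In any subinterval of either, we can thus count the elements
of $B\oplus B'$ with two queries. Binary search finds each of them.
\end{proof}

\paragraph{Log-Concave Distributions.}
Let $K=[-\Lambda,\Lambda]^V$. A distribution on $K$ is \emph{admissible} if its
density is proportional to $\exp(-\|p\|_2^2/(2\Lambda^2)-U(p))$ for a convex
function $U:\mathbb R^V\to\mathbb R$. The next lemma measures the effect of one
cut. It follows from standard inequalities (see Appendix~\ref{app:proofs}).

\begin{lemma}\label{lem:gain}
Let $\mu$ be admissible, and let $Y$ be concave and $L$-Lipschitz in the
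Euclidean norm. Suppose that $u=\Ex_\mu Y\ge0$, and let $\rho\ge\Lambda^2L^2$.
Then, reading $0/0$ as $0$,
\[
 -\ln\Ex_\mu\exp(-Y_+)\ \ge\
 \max\Bigl\{\frac{u}{5(1+\rho)},\ \frac{u^2}{2(u+\rho)}\Bigr\}.
\]
\end{lemma}

\subsection{The Framework}

Everything reduces to the following subroutine, which handles the range of
$\Delta$ around $\sqrt r$. Here $\kappa_0$ is a sufficiently large constant.

\begin{theorem}\label{thm:main}
Suppose that $n$, $\nu$, and $\Delta$ are powers of two with
$r\le\nu^{45}\le n$, $\nu\ge\log^{\kappa_0}n$, $n\ge4$, and
$\nu^{22}\le\Delta\le\nu^{23}$. Given a common independent set $I$ with
$|I|+\Delta\le r$, we can find one of size at least $|I|+\Delta/2$ with
probability at least $1/2$, using $\tO(n\nu^{22})$ rank queries.
\end{theorem}

\begin{theorem}[Matroid Intersection]\label{thm:formal}
There is a randomized algorithm that always returns a largest set in
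$\cI_1\cap\cI_2$. For $r\ge1$, it makes $\tO(nr^{22/45})$ rank queries, both in
expectation and with probability at least $1-1/n$.
\end{theorem}

\begin{proof}
A $1/2$-approximation gives a power of two $\nu$ with $r\le\nu^{45}=O(r)$. Add
loops so that $n$ is a power of two and $n\ge\max(4,\nu^{45})$. This increases
$n$ by a constant factor. If $\nu<\log^{\kappa_0}n$, then $r$ is
polylogarithmic, and repeated augmentation by Lemma~\ref{lem:known} suffices.

Otherwise, apply Lemma~\ref{lem:known} with $\epsilon=\nu^{-22}$ to get $I$
with $r-|I|\le\nu^{23}$. For $\Delta=\nu^{23},\nu^{23}/2,\dots,\nu^{22}$, call
Theorem~\ref{thm:main} $O(\log n)$ times. Abort any call that exceeds its query
bound or cannot proceed, and replace $I$ whenever a call returns a larger
common independent set. If $r-|I|<2\Delta$ before these calls, then at most two
successes make $r-|I|<\Delta$. So with probability at least $1-1/n$ we end with
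$r-|I|<\nu^{22}$. Finally, augment $I$ until it is optimal. This costs
$\tO(n\nu^{22})$ queries in the good case and $\tO(nr)$ otherwise.
\end{proof}

\section{The Algorithm}\label{sec:algorithm}

We now prove Theorem~\ref{thm:main}. Its hypotheses make $\nu$ larger than any
fixed power of $\log n$, and make $\log n$ larger than any fixed constant.

It is convenient to merge the two matroids. Let $k=|I|+\Delta\le\nu^{45}$ and
$E=V\times\{1,2\}$. Let $\cM$ be the matroid on $E$ whose bases are the sets
\[
 B=(S_1\times\{1\})\cup((V\setminus S_2)\times\{2\}),
 \qquad S_1\in\cI_1,\quad S_2\in\cI_2,\quad |S_1|=|S_2|=k.
\]
It is the direct sum of a truncation of $\cM_1$ and the dual of a truncation of
$\cM_2$, so a rank query to it costs $O(1)$ queries. From now on, ``basis''
means a basis of $\cM$. Any two bases differ in at most $4k$ elements.

The \emph{excess} of $B$ is $\chi(B)=\mathbf 1_{S_1}-\mathbf 1_{S_2}$. A vector
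$q\in\mathbb R^V$ gives the weight $q(v)$ to both $(v,1)$ and $(v,2)$, so that
$q(B)-q(B')=\ip{\chi(B)-\chi(B')}{q}$. Since $k\le r$, some basis has excess
zero. Extending $I$ greedily in both matroids gives a \emph{reference basis}
$A$ with $\|\chi(A)\|_1\le2\Delta$. Our goal is a basis $B$ with
$\|\chi(B)\|_1\le\Delta$, because then $|S_1\cap S_2|\ge k-\Delta/2$.

We use the following parameters. The constants $\kappa_1,\kappa_2$ and the
constant in $T$ are fixed below, in such a way that $R$, $H$, and $T$ are
powers of two.
\begin{center}
\begin{tabular}{ll}
$\sigma=\nu^{10}$, \ $b=\lceil10\sigma\ln n\rceil$ & scale and range of the noise\\
$R=n/\nu^{33}$ & number of perturbed copies\\
$D=\kappa_1\nu^{35}$ & decrease required for a price change\\
$N=\lceil24\nu^{45}b/D\rceil=\Theta(\nu^{20}\log n)$ & bound on the number of price changes\\
$H=512D/\Delta$ & width of a window\\
$m_0=\kappa_2\nu^{18}$ & threshold between small and large patches\\
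$\beta=n/\nu^{20}$, \ $\Lambda=4\beta/\Delta$ & tolerance of an epoch, radius of the cube $K$\\
$T=\Theta(\nu^{20}\log n)$ & number of completed epochs
\end{tabular}
\end{center}
They satisfy
\begin{equation}\label{eq:params}
 48b\le H=O(\nu^{13}),\qquad RD=\kappa_1n\nu^2,\qquad
 RNH=\tO(n),\qquad \Lambda/R\le4\nu^{-9}.
\end{equation}

\subsection{Smoothing}\label{sec:smoothing}

For each \emph{copy} $i\in[R]$ and each $e\in E$, draw an independent integer
$\zeta_i(e)$, where the value $j$ has probability proportional to
$\exp(-|j|/\sigma)$. Let $\xi_i(e)=\zeta_i(e)+2b$ for $e\in A$, and
$\xi_i(e)=\zeta_i(e)-2b$ for $e\notin A$. This noise is drawn only once. The
smoothed dual objective is the convex function
\[
 F(q)=\frac1R\sum_{i\in[R]}\max_B
 \bigl(\ip{\chi(B)}{q}+\xi_i(B)-\xi_i(A)\bigr).
\]

A \emph{price vector} is a vector $q\in\mathbb Z^V$ with $\|q\|_\infty<NH$. The
algorithm maintains a price vector $q$ and, for each copy, a $w_i$-maximum
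basis $B_i$, where $w_i=q+\xi_i$. We write $x=\frac1R\sum_i\chi(B_i)$.

A pair $(i,e)\in[R]\times E$ is \emph{active} if $e\in B_i\oplus A$. It is
\emph{$d$-tight} if $\slack_{w_i}(e)\le d$. The prices divide $E$ into
\emph{buckets} $E_j=\{e:\lfloor q(e)/H\rfloor=j\}$, which are empty unless
$-N\le j<N$. A \emph{cell} is a set $\{i\}\times E_j$.

The following lemma says that tight pairs are rare compared with active ones.
It holds for all prices at once, so the algorithm may choose its prices after
seeing the noise. The proof is in Appendix~\ref{app:proofs}.

\begin{lemma}\label{lem:noise}
With probability at least $1-1/n$, all $|\zeta_i(e)|$ are at most $b$, and the
following holds for every price vector $q$. There are numbers $a_j\ge0$ with
$\sum_ja_j\le4k$ such that, for every union $\cX$ of cells, writing $a(\cX)$
for the sum of $a_j$ over the cells $\{i\}\times E_j$ of $\cX$:
\begin{enumerate}[label=(\alph*)]
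\item for every choice of the maximum bases $B_i$, the number of active pairs
in $\cX$ differs from $a(\cX)$ by at most $n\nu^7$;
\item for every integer $0\le d\le\nu^3$, the number of $d$-tight pairs in
$\cX$ is $O\bigl((d+1)a(\cX)/\sigma+n\log n\bigr)$, with an absolute hidden
constant.
\end{enumerate}
\end{lemma}

We condition on this event. Then $\xi_i(e)\in[b,3b]$ for $e\in A$, and
$\xi_i(e)\in[-3b,-b]$ for $e\notin A$. We can therefore start with $q=0$ and
$B_i=A$ for all $i$.

By~(b), the total number of $20$-tight pairs is
$O(kR/\sigma+n\log n)=O(n\nu^2)$. We fix $\kappa_1$ so that this number is at
most $RD/2$. For any bases $B'_1,\dots,B'_R$, define
\[
 x'=\frac1R\sum_i\chi(B_i'),\qquad
 c=\frac1R\sum_i\bigl(w_i(B_i)-w_i(B_i')\bigr)\ge0 .
\]
Counting the $20$-tight pairs separately and using~\eqref{eq:slack} for the
others gives
\begin{equation}\label{eq:recourse}
 \|x'-x\|_1\le\frac1R\sum_i|B_i\oplus B_i'|\le\frac D2+\frac c8 .
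\end{equation}
If each $B'_i$ is $(w_i+z)$-maximum, then $x'$ is a subgradient of $F$ at
$q+z$, and
\begin{equation}\label{eq:value}
 F(q+z)-F(q)=\ip{x'}{z}-c .
\end{equation}

\subsection{Price Adjustment}\label{sec:prices}

A \emph{step} is a vector $z$ of even integers with $F(q+z)\le F(q)-D$. To
\emph{move} along a step is to replace $q$ by $q+z/2$ and update the bases
$B_i$ by Lemma~\ref{lem:local}. Going only halfway limits how much the bases
change. Every move that we make will increase $\|q\|_\infty$ by at most $H/16$.

\begin{lemma}\label{lem:moves}
The total decrease of $F$ is at most $ND/2$, there are at most $N$ moves, and
$\|q\|_\infty\le NH/16$ throughout. All moves together make $\tO(n\nu^{22})$
queries and $\tO(n\nu^{22})$ single-element changes to the bases $B_i$.
\end{lemma}

\begin{proof}
We have $F(0)=0$. A basis of excess zero shows that $F\ge-12kb\ge-ND/2$
everywhere. By convexity, a move decreases $F$ by some $\delta\ge D/2$. This
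proves the first sentence.

Consider one move, with new bases $B'_i$. By~\eqref{eq:value} and the
subgradient inequality,
\[
 c-\delta=\ip{x'}{z/2}\le F(q+z)-F(q+z/2)\le\delta .
\]
So $c\le2\delta$, and by~\eqref{eq:recourse} the bases change in $O(R\delta)$
elements. All weights lie in $(-NH,NH)$, so the update costs
$O(RNH+R\delta\log n)$ queries. Sum over the moves and use~\eqref{eq:params}.
\end{proof}

To obtain steps from real vectors we use the following \emph{rounding} of
$z^\circ\in\mathbb R^V$. Round $z^\circ(v)$ to an even integer, downward if
$x(v)\ge0$ and upward otherwise. The result $z$ satisfies
\begin{equation}\label{eq:round}
 \|z-z^\circ\|_\infty\le2,\qquad \ip{x}{z}\le\ip{x}{z^\circ}.
\end{equation}

We need the active pairs to be spread over many buckets. Let
$\alpha_j=\frac1R\sum_i|(B_i\oplus A)\cap E_j|$. Bucket $j$ is \emph{heavy} if
$\alpha_j>\nu^{25}$. Let $\alpha$ be the sum of $\alpha_j$ over the heavy
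buckets. The current state is \emph{balanced} if $\alpha\le\nu^{40}$. If it is
not, then compressing the prices around the heavy buckets lowers $F$.

\begin{lemma}\label{lem:balance}
In an unbalanced state we can find, without queries, a step $z$ with
$\|q+z/2\|_\infty\le\|q\|_\infty+1$.
\end{lemma}

\begin{proof}
Let $\psi:\mathbb R\to\mathbb R$ be continuous, with $\psi(0)=0$, slope $1/b$
on the union of the intervals $[(j-1)H,(j+2)H]$ over heavy $j$, and slope $0$
elsewhere. Let $z$ be the rounding of $-\psi(q)$, where $\psi$ acts on each
coordinate. The bound on $\|q+z/2\|_\infty$ is immediate.

We first bound the linear term. An exchange pair $(f,e)$ from $B_i$ to $A$ has
$w_i(f)\ge w_i(e)$, and thus $q(f)-q(e)\ge2b$. So $\psi(q(f))-\psi(q(e))$ is
nonnegative, and it is at least $2$ if $f$ or $e$ lies in a heavy bucket. Over
all copies, at least $R\alpha/2$ pairs meet a heavy bucket. Hence
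$\ip{x-\chi(A)}{\psi(q)}\ge\alpha$. There are at most $\alpha/\nu^{25}$ heavy
buckets, so
\[
 |\ip{\chi(A)}{\psi(q)}|\le2\Delta\cdot\frac{3H\alpha}{b\nu^{25}}
 =O(\alpha/\log n)\le\alpha/2 .
\]
By~\eqref{eq:round}, $\ip{x}{z}\le-\alpha/2$.

Now let $B'_i$ be $(w_i+z)$-maximum. Then
\[
 F(q+z)-F(q)-\ip xz=\frac1R\sum_i\bigl((w_i+z)(B_i')-(w_i+z)(B_i)\bigr).
\]
Take an exchange pair $(f,e)$ from $B_i$ to $B_i'$, and let
$\ell=w_i(f)-w_i(e)\ge0$. Since $q(f)-q(e)\le\ell+6b$, we have
$z(e)-z(f)\le\ell/b+10$. The pair thus contributes at most $10-\ell/2$ to the
sum, which is positive only if $(i,e)$ is $20$-tight. It follows that
$F(q+z)-F(q)\le-\alpha/2+5D\le-D$.
\end{proof}

\subsection{Patches}\label{sec:patches}

Fix $q$ and the bases $B_i$. For an integer $\theta$, define the \emph{window}
\[
 W_{i,\theta}=\{e:\theta\le w_i(e)<\theta+H\}.
\]
A basis $C$ is \emph{local} to $W_{i,\theta}$ if
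$C\oplus B_i\subseteq W_{i,\theta}$. For a fixed copy $i$ and a fixed
\emph{shift} $s\in\{0,\dots,H-1\}$, the windows $W_{i,jH+s}$ with $-N\le j<N$
partition $E$. They are the level sets of
$\omega_{i,s}(e)=\lfloor(w_i(e)-s)/H\rfloor$.

\begin{lemma}\label{lem:combine}
A set is an $\omega_{i,s}$-maximum basis if and only if it has the form
$B_i\oplus\bigcup_j(C^j\oplus B_i)$, where each $C^j$ is a basis local to
$W_{i,jH+s}$.
\end{lemma}

\begin{proof}
By F2, $B_i$ is $\omega_{i,s}$-maximum. A basis local to one of these windows
has the same $\omega_{i,s}$-weight as $B_i$, so it is also
$\omega_{i,s}$-maximum. Both directions now follow from the last part of F2.
\end{proof}

A single shift misses the exchanges that cross its window boundaries, so we
average over all shifts. A \emph{piece} is a pair $P=(i,j)$ with $i\in[R]$ and
$-N\le j<N$. A \emph{patch} for $P$ is a sequence of bases $C_0,\dots,C_{H-1}$
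in which $C_s$ is local to $W_{i,jH+s}$. Its \emph{vector} is
\[
 y=\frac1H\sum_{s}\bigl(\chi(C_s)-\chi(B_i)\bigr).
\]
Each patch comes with a \emph{size} $m$, meaning that all the sets
$C_s\oplus B_i$ lie in one set of $m$ elements and that
$\sum_s|C_s\oplus C_{s+1}|\le4m$. Then $\|\chi(C_s)-\chi(B_i)\|_2^2\le2m$, and
hence $\|y\|_2^2\le2m$. The \emph{trivial} patch has $C_s=B_i$ for all $s$ and
size $0$. By Lemma~\ref{lem:combine}, for any choice of one patch per piece,
$x+\frac1R\sum_Py_P$ is the average excess of $RH$ bases.

We next construct patches for a given direction. Let $z^\circ\in\mathbb R^V$
have rounding $z$, and suppose that both have $\ell_\infty$-norm at most
$H/16$. Let $B_i'$ be the $(w_i+z)$-maximum basis defined from $B_i$ as in
Lemma~\ref{lem:local}, and let $x'$ and $c$ be as in
Section~\ref{sec:smoothing}. For $P=(i,j)$, put
\begin{gather*}
 X_P=\{e\in B_i\oplus B_i':(j-1)H\le(w_i+z)(e)<(j+3)H\},\\
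 m_P=|X_P|,\qquad c_P=\frac1R\sum_{e\in X_P}\slack_{w_i}(e).
\end{gather*}
In each copy, an element lies in at most four of the sets $X_P$. So
\eqref{eq:slack} and~\eqref{eq:recourse} give
\begin{equation}\label{eq:totals}
 \sum_Pm_P\le R(2D+c/2),\qquad\sum_Pc_P\le8c .
\end{equation}

\begin{lemma}\label{lem:patch}
For any piece $P$, we can compute $m_P$ with $O(H)$ queries. With
$O(m_P\log n)$ more queries, we can deterministically compute $c_P$ and a patch
of size $m_P$. The vectors $y_P$ of these patches satisfy
\[
 \Bigl\langle x+\frac1R\sum_Py_P,\ z^\circ\Bigr\rangle
 \ \ge\ F(q+z)-F(q)+\frac c2-D .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:local} gives $m_P$ and $X_P$, and Lemma~\ref{lem:search} gives
the slacks. Let $C_s$ maximize $z^\circ$ among the bases that agree with $B_i$
outside $(B_i\oplus B_i')\cap W_{i,jH+s}$, which is a subset of $X_P$.

To compute these bases, give each free element its weight in $z^\circ$, and
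freeze every other element by a very large positive or negative weight. Start
with all elements frozen, so that $B_i$ is the maximum basis. As $s$ runs from
$0$ to $H-1$, each element of $X_P$ is freed at most once and frozen again at
most once. By F3 and Lemma~\ref{lem:search}, each such change takes at most one
exchange and $O(\log n)$ queries. This proves the bounds on the size and on the
queries.

For the inequality, fix $i$ and $s$, and write $\omega=\omega_{i,s}$. Start
from $B_i'$. While the current basis is not $\omega$-maximum, some exchange
pair from it to $B_i$ increases $\omega$ by at least $1$. Perform that
exchange, which decreases $z^\circ$ by at most $H/8$. After at most
$\omega(B_i)-\omega(B_i')$ exchanges, we reach an $\omega$-maximum basis $B''$
with $B''\oplus B_i\subseteq B_i'\oplus B_i$. By Lemma~\ref{lem:combine}, $B''$
splits into local bases. Each is a candidate for the basis $C_s^{(i,j)}$ in the
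patch of the corresponding piece $(i,j)$. Therefore
\[
 \sum_j\bigl(z^\circ(C^{(i,j)}_s)-z^\circ(B_i)\bigr)\ge
 z^\circ(B_i')-z^\circ(B_i)
 -\frac H8\bigl(\omega_{i,s}(B_i)-\omega_{i,s}(B_i')\bigr).
\]
We have $\sum_s\omega_{i,s}(e)=w_i(e)-H+1$ and $|B_i|=|B_i'|$. Averaging over
$s$ and $i$ thus gives
\[
 \Bigl\langle x+\frac1R\sum_Py_P,\ z^\circ\Bigr\rangle\ge\ip{x'}{z^\circ}-\frac c8 .
\]
Finally, \eqref{eq:round}, \eqref{eq:value}, and~\eqref{eq:recourse} give
\[
 \ip{x'}{z^\circ}\ge\ip{x'}{z}-2\|x'-x\|_1\ge F(q+z)-F(q)+\frac{3c}4-D. \qedhere
\]
\end{proof}

A patch can be large only if $c_P$ is large or the piece has many tight pairs.
To make this precise, for $P=(i,j)$ let $\tau_P$ be the number of $\nu^3$-tight
pairs in the six cells $\{i\}\times E_{j'}$ with $j-2\le j'\le j+3$. This
number does not depend on the direction. These cells contain
$\{i\}\times X_P$, because $\|\xi_i+z\|_\infty<H$. Hence
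\begin{equation}\label{eq:size}
 m_P\le\tau_P+Rc_P/\nu^3 .
\end{equation}

\begin{lemma}\label{lem:tight}
If $\kappa_2$ is large enough, then in every balanced state
$\sum_{P:\,\tau_P>m_0/2}\tau_P=O(n\log n)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:noise}(a) to all cells of the buckets with
$a_j>\alpha_j$. This gives $\sum_j(a_j-\alpha_j)_+\le n\nu^7/R=\nu^{40}$. Since
the state is balanced, $\sum_j(a_j-\nu^{25})_+\le2\nu^{40}$.

Suppose that $h$ pieces have $\tau_P>m_0/2$, and let $\cX$ be the union of
their cells. Then $a(\cX)\le6h\nu^{25}+2R\nu^{40}=6h\nu^{25}+2n\nu^7$. Each
cell belongs to at most six pieces. By Lemma~\ref{lem:noise}(b), the sum in the
statement is therefore $O(h\nu^{18})+O(n\log n)$. It is also at least $hm_0/2$.
For large $\kappa_2$, the first term is thus at most half of the sum.
\end{proof}

\subsection{Cutting Planes}\label{sec:cuts}

The main loop runs in \emph{epochs}. An epoch is either \emph{abandoned}, when
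it finds a step, or \emph{completed}, in which case it records a convex
function. The loop ends after $T$ completed epochs.

\paragraph{An Epoch.}
Let $U_1,\dots,U_t$ be the functions recorded so far. Let $\mu_0$ be the
distribution on $K$ with density proportional to
$\exp(-\|p\|_2^2/(2\Lambda^2)-U_1(p)-\dots-U_t(p))$.

We first move by Lemma~\ref{lem:balance} until the state is balanced. For each
piece $P$ we then keep a list of \emph{stored} patches, which initially
contains only the trivial one. Let $\cY_P$ be the set of their vectors and let
$\bar m_P$ be their largest size. Define
\[
 U(p)=\ip xp+\frac1R\sum_P\max_{y\in\cY_P}\ip yp,\qquad
 \Gamma=\ln\Ex_{\mu_0}\exp(-U).
\]
Let $\mu$ be the admissible distribution with density $\exp(-U-\Gamma)$
relative to $\mu_0$, and let $\bar p$ be its mean. None of these objects
requires a query. As soon as $\Gamma\le\beta$, the epoch is completed and we
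record $U$. Until then, we repeat the following round.

\paragraph{A Round.}
Let $z^\circ=(4D/\Gamma)\,\bar p$, and let $z$ be its rounding. Both have
$\ell_\infty$-norm at most $16D/\Delta+2\le H/16$, so
Section~\ref{sec:patches} applies. Choose uniformly among the following
$2NR+1$ actions.
\begin{itemize}
\item \emph{Test.} Compute $F(q+z)$ by Lemma~\ref{lem:local}. If $z$ is a step,
then move along it and abandon the epoch.
\item \emph{Visit a piece $P$.} Compute $m_P$, and let
$m_P^*=\max(m_P,\bar m_P)$. Call $P$ \emph{large} if $m_P^*>m_0$ and
\emph{small} otherwise. If $P$ is small, end the round here with probability
$1-\nu^{-2}$. If the round continues, compute $c_P$ and the patch of
Lemma~\ref{lem:patch}. Put
\[
 Y_P(p)=\frac1R\Bigl(\ip{y_P}{p}-\max_{y\in\cY_P}\ip yp\Bigr),
 \qquad u_P=\Ex_\mu Y_P .
\]
Store the patch if
\begin{equation}\label{eq:accept}
 u_P/\Gamma\ge c_P/(128D).
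\end{equation}
\end{itemize}

Storing the patch adds $(Y_P)_+$ to $U$. It therefore decreases $\Gamma$ by
$g_P=-\ln\Ex_\mu\exp(-(Y_P)_+)$. The function $Y_P$ is concave, with Lipschitz
constant at most $2\sqrt{2m_P^*}/R$. By Lemma~\ref{lem:gain}
and~\eqref{eq:params}, a patch satisfying~\eqref{eq:accept} has
\begin{equation}\label{eq:gain}
 g_P\ge\max\Bigl\{\frac{u_P}{5(1+\rho_P)},\ \frac{u_P^2}{2(u_P+\rho_P)}\Bigr\},
 \qquad\text{where }\rho_P=\frac{128\,m_P^*}{\nu^{18}} .
\end{equation}

We define the \emph{progress} of a round as follows. If the round stores a
patch, its progress is $g_P/\Gamma$, with $\Gamma$ taken at the start of the
round. If it moves, its progress is the decrease of $F$ divided by $D$.
Otherwise its progress is zero. We first bound the total progress, and then
show that queries are paid for by progress.

\begin{lemma}\label{lem:potential}
The rounds of one epoch, excluding a round that completes it, make $O(\log n)$
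progress. All rounds together make $\tO(\nu^{20})$ progress. After $T$
completed epochs,
\begin{equation}\label{eq:certificate}
 \min_{p\in K}\ \frac1T\sum_{t=1}^TU_t(p)\ge-2\beta .
\end{equation}
\end{lemma}

\begin{proof}
Every function $U$ is a maximum of linear functions whose coefficient vectors
are averages of excesses. So $U(0)=0$ and $|U(p)-U(p')|\le\|p-p'\|_1$. In
particular, $\Gamma\le\Lambda n$. A round that lowers $\Gamma$ to
$\Gamma'>\beta$ makes progress $1-\Gamma'/\Gamma\le\ln(\Gamma/\Gamma')$. Within
an epoch these terms sum to at most $\ln(\Lambda n/\beta)=O(\log n)$.

Suppose that $t\le T$ epochs have been completed, with final values
$\Gamma_1,\dots,\Gamma_t\le\beta$. Let $\Psi=U_1+\dots+U_t$, and let $\gamma$
be the distribution $\mu_0$ of the first epoch. The normalizing constants
telescope, so $\Gamma_1+\dots+\Gamma_t=\ln\Ex_\gamma\exp(-\Psi)$. Let $p^*$
minimize $\Psi$ on $K$, and let $\epsilon=1/(2\Lambda nT)$. The set
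$(1-\epsilon)p^*+\epsilon K$ has $\gamma$-measure at least
$\epsilon^n\exp(-n/2)$, and $\Psi\le\Psi(p^*)+1$ on it. Therefore
\begin{equation}\label{eq:volume}
 \Gamma_1+\dots+\Gamma_t\ \ge\ -\Psi(p^*)-O(n\log n)\ \ge\ -\Psi(p^*)-T\beta ,
\end{equation}
where we choose the constant in $T$ to make the last inequality hold. Taking
$t=T$ proves~\eqref{eq:certificate}.

The round that completes the $j$-th epoch makes progress at most
$1+(\beta-\Gamma_j)/\beta$. Since $\Psi(p^*)\le\Psi(0)=0$, inequality
\eqref{eq:volume} shows that these rounds make at most $3T$ progress in total.
By Lemma~\ref{lem:moves}, the moves make at most $N/2$ progress, and there are
at most $T+N$ epochs. Together these bounds give $\tO(\nu^{20})$.
\end{proof}

In the first claim of Lemma~\ref{lem:potential}, and in its use below, we count
only the progress made by storing patches; a move ends its epoch and is
accounted for by Lemma~\ref{lem:moves}.

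Large stored patches weaken~\eqref{eq:gain}. The purpose of
rule~\eqref{eq:accept} is to keep their total size small.

\begin{lemma}\label{lem:stored}
Throughout an epoch, including at its end,
$\sum_{P:\,\bar m_P>m_0}\bar m_P=O(n\log n)$.
\end{lemma}

\begin{proof}
Pieces with $m_0<\bar m_P\le2\tau_P$ contribute $O(n\log n)$ by
Lemma~\ref{lem:tight}. For any other piece in the sum, consider the first round
that stored a patch of size $m=\bar m_P$ for it. In that round $m_P^*=m$, and
\eqref{eq:size} gives $c_P\ge\nu^3m/(2R)$. By \eqref{eq:accept}
and~\eqref{eq:params}, $u_P=\Omega(\Gamma\nu m/n)$. By~\eqref{eq:gain} and
$\Gamma>n/\nu^{20}$, the progress of that round is at least
\[
 \frac1{4\Gamma}\min\Bigl\{u_P,\frac{u_P^2}{\rho_P}\Bigr\}
 =\Omega\Bigl(\min\Bigl\{\frac{\nu m}n,\frac{\Gamma\nu^{20}m}{n^2}\Bigr\}\Bigr)
 =\Omega\Bigl(\frac mn\Bigr).
\]
By Lemma~\ref{lem:potential}, these sizes sum to $O(n\log n)$, apart from the
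patch that completes the epoch. That patch has size at most $2n$.
\end{proof}

Define the \emph{cost} of a round as its number of queries plus the size of any
patch that it computes. We leave out the queries made by a move, which
Lemma~\ref{lem:moves} already counts.

\begin{lemma}\label{lem:round}
The main loop ends with probability one, and the expected total cost of its
rounds is $\tO(n\nu^{22})$.
\end{lemma}

\begin{proof}
Condition on the history before a round. This determines $c$ and, for every
piece, the quantities $m_P,c_P,y_P,u_P$, although the round examines at most
one piece. Let $\Theta=1+c/(8D)$. We sum the expected cost and the expected
progress over the $2NR+1$ actions.

\emph{Cost.} By~\eqref{eq:size}, each piece has $m_P\le2\tau_P$ or
$m_P\le2Rc_P/\nu^3$. Lemmas~\ref{lem:tight} and~\ref{lem:stored}
and~\eqref{eq:totals} then give
\begin{equation}\label{eq:large}
 \sum_{P\text{ large}}m_P^*=O(n\log n+Rc/\nu^3)=O(\Theta n\log n).
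\end{equation}
By \eqref{eq:totals} and~\eqref{eq:params}, $\nu^{-2}\sum_Pm_P=O(\Theta n)$.
The test and the computations of all the $m_P$ take $O(RNH)=\tO(n)$ queries. So
the expected costs of the actions sum to $\tO(\Theta n)$.

\emph{Progress.} Let $\delta=F(q)-F(q+z)$. If $\delta\ge\Theta D$, then the
test moves, and by convexity its progress is at least $\Theta/2$. Assume now
that $\delta<\Theta D$. The relative entropy of $\mu$ with respect to $\mu_0$
is $-\Ex_\mu U-\Gamma$, so $-\Ex_\mu U\ge\Gamma$. With Lemma~\ref{lem:patch},
this gives
\[
 \sum_Pu_P=\Bigl\langle x+\frac1R\sum_Py_P,\ \bar p\Bigr\rangle-\Ex_\mu U
 \ \ge\ \frac{\Gamma}{4D}\Bigl(\frac c2-\delta-D\Bigr)+\Gamma .
\]
Call a piece \emph{good} if it satisfies~\eqref{eq:accept}. By
\eqref{eq:totals}, the other pieces contribute at most $\Gamma c/(16D)$ to this
sum. Hence
\[
 \sum_{P\text{ good}}\frac{u_P}\Gamma\ \ge\
 \frac34+\frac c{16D}-\frac\delta{4D}\ \ge\ \frac12+\frac c{32D}\ \ge\ \frac\Theta4 .
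\]
So either the small good pieces or the large good pieces have
$\sum u_P\ge\Gamma\Theta/8$.

A small piece has $\rho_P=O(1)$, so a small good piece has $g_P=\Omega(u_P)$
by~\eqref{eq:gain}. Its patch is computed with probability $\nu^{-2}$. In the
first case, the expected progress of the actions thus sums to
$\Omega(\Theta/\nu^2)$.

In the second case, let all sums range over the large good pieces.
By~\eqref{eq:large},
\[
 \sum\rho_P=O(\Theta n\nu^{-18}\log n)=O(\Gamma\Theta\nu^2\log n).
\]
By~\eqref{eq:gain} and the Cauchy--Schwarz inequality,
\[
 \sum\frac{g_P}\Gamma\ \ge\
 \frac{(\sum u_P)^2}{2\Gamma\,(\sum u_P+\sum\rho_P)}
 =\Omega\Bigl(\frac{\Theta}{\nu^2\log n}\Bigr).
\]

In every case, the conditional expected cost of the round is at most
$\tO(n\nu^2)$ times its conditional expected progress. Summing over the rounds
and applying Lemma~\ref{lem:potential} bounds the expected total cost by
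$\tO(n\nu^{22})$. Every round has positive integer cost, so the number of
rounds is finite with probability one.
\end{proof}

\subsection{Rounding}\label{sec:rounding}

It remains to turn~\eqref{eq:certificate} into a single basis. The
\emph{variation} of a sequence of bases $B^1,\dots,B^L$ is
$\sum_{a<L}|B^a\oplus B^{a+1}|$.

\begin{lemma}\label{lem:sequence}
Let $M$ be the total size of the patches stored in the completed epochs.
Without further queries, we can construct a sequence of $TRH$ bases that has
variation $O(M)+\tO(n\nu^{22})$ and whose average excess has $\ell_1$-norm at
most $\Delta$.
\end{lemma}

\begin{proof}
Let $x_t$ and $B_{t,i}$ be the values of $x$ and $B_i$ in the $t$-th completed
epoch. For each pair $(t,P)$, choose a probability distribution on its stored
patches, with mean vector $\bar y_{t,P}$, and put
\[
 \bar x=\frac1T\sum_t\Bigl(x_t+\frac1R\sum_P\bar y_{t,P}\Bigr).
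\]
By~\eqref{eq:certificate} and the minimax theorem, some choice satisfies
$-\Lambda\|\bar x\|_1=\min_{p\in K}\ip{\bar x}{p}\ge-2\beta$. That is,
$\|\bar x\|_1\le\Delta/2$.

The choices that give this $\bar x$ form a polytope. It is defined by
nonnegativity, one equation for each $(t,P)$, and $n$ further equations. Take a
vertex. Then at most $n$ pairs $(t,P)$ are \emph{fractional}, meaning that they
use more than one patch. By Lemma~\ref{lem:stored},
\begin{equation}\label{eq:fractional}
 \sum_{(t,P)\text{ fractional}}\bar m_{t,P}\le nm_0+O(Tn\log n)=O(Tn\log n).
\end{equation}

Let $Q=\Theta(\nu^2)$ be a power of two, and divide the $H$ shifts into $Q$
equal blocks of consecutive shifts. For each $(t,P)$ and each block,
independently draw a patch from the chosen distribution, and use its local
bases for the shifts in that block. For each $(i,t,s)$, combine the local bases
of the pieces of copy $i$ by Lemma~\ref{lem:combine}. This gives $TRH$ bases,
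and their average excess $\hat x$ has expectation $\bar x$.

One draw contributes to $\hat x$ a vector of squared norm at most
$2\bar m_{t,P}/(TRQ)^2$, and only the fractional pairs are random. By
independence and~\eqref{eq:fractional},
\[
 \Ex\|\hat x-\bar x\|_1^2\le n\,\Ex\|\hat x-\bar x\|_2^2
 =O\Bigl(\frac{n^2\log n}{TR^2Q}\Bigr)=O\Bigl(\frac{\nu^{46}}Q\Bigr).
\]
If the constant in $Q$ is large enough, this is at most $\Delta^2/4$. We can
therefore fix an outcome with $\|\hat x\|_1\le\Delta$.

List the bases in lexicographic order of $(i,t,s)$. A non-fractional pair
contributes to the variation at most a constant times the size of its patch,
for a total of $O(M)$. A fractional pair contributes $O(Q\bar m_{t,P})$, for a
total of $\tO(n\nu^{22})$ by~\eqref{eq:fractional}. The changes from $B_{t,i}$
to $B_{t+1,i}$ contribute $\tO(n\nu^{22})$ by Lemma~\ref{lem:moves}. Passing
from each copy to the next contributes at most $4kR=O(n\nu^{12})$ in total.
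\end{proof}

\begin{lemma}\label{lem:euler}
Let $B^1,\dots,B^L$ be a sequence of bases of variation $S$, where $L$ is a
power of two. With $O(S\log L\log n)$ queries, we can find a basis $B$ with
$\|\chi(B)\|_1\le\|\frac1L\sum_a\chi(B^a)\|_1$.
\end{lemma}

\begin{proof}
We show how to halve $L$ with $O(S\log n)$ queries, without increasing the
variation or the norm of the average excess. Pair $B^{2a-1}$ with $B^{2a}$. A
\emph{disagreement at $v\in V$} consists of a pair and an element of
$\{v\}\times\{1,2\}$ that lies in exactly one basis of the pair. Let $\deg(v)$
be the number of disagreements at $v$, and let $h=\sum_a\chi(B^a)$. Since $L$
is even, $h(v)\equiv\deg(v)\pmod2$.

Suppose that a pair $\{C,C'\}$ disagrees on an element $e\in C\setminus C'$ at
$v$. By F1 and Lemma~\ref{lem:search}, we can find $f\in C'\setminus C$ such
that $C-e+f$ is a basis, and replace $C$ by it. Alternatively, we can find
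$f\in C'\setminus C$ such that $C'-f+e$ is a basis, and replace $C'$ by it. So
for either sign $\epsilon\in\{-1,1\}$, there is an operation with $O(\log n)$
queries that removes one disagreement at $v$ and one at some $v'$, adds
$\epsilon$ to $h(v)$, and subtracts $\epsilon$ from $h(v')$.

A \emph{walk} starts at some $v_0$ with $\deg(v_0)>0$ and applies this
operation. It continues from $v'$ with the same sign until it reaches some
$v_1$ with $\deg(v_1)=0$. Its net effect on $h$ is to add $\epsilon$ at $v_0$
and subtract $\epsilon$ at $v_1$. If some degree is odd, we start there. Then
$h(v_0)\ne0$, and we choose $\epsilon$ to decrease $|h(v_0)|$, so $\|h\|_1$
does not increase. If all degrees are even, then parity forces $v_1=v_0$, and
$h$ does not change.

Perform walks until no disagreement remains, which takes at most $S$
operations. The two bases of each pair are now equal, and we keep one of them.
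The kept basis lies between the intersection and the union of the original
pair. For each element, the new membership sequence is thus a subsequence of
the old one, so the variation has not increased.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute $A$, draw the noise, and run the main loop. Then apply
Lemmas~\ref{lem:sequence} and~\ref{lem:euler}. On the event of
Lemma~\ref{lem:noise}, we obtain a basis $B$ with $\|\chi(B)\|_1\le\Delta$, and
hence a common independent set of size at least $|I|+\Delta/2$. On that event,
Lemmas~\ref{lem:moves} and~\ref{lem:round} bound the expected number of queries
in the main loop, as well as $\Ex M$, by $\tO(n\nu^{22})$. The rounding
therefore also makes $\tO(n\nu^{22})$ queries in expectation. Stop the
algorithm if it exceeds ten times the total of these bounds. By Markov's
inequality, it succeeds with probability at least $1/2$.
\end{proof}

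\section{Concluding Remarks}\label{sec:conclusion}

We have shown that matroid intersection needs polynomially fewer than
$n\sqrt r$ rank queries. The exponent $22/45$ comes from balancing our
estimates, and we have no reason to think that it is optimal. Whether
$n^{1+o(1)}$ queries suffice remains open.

Our bound concerns queries only. Between queries, the algorithm integrates
log-concave functions and solves a linear program, and we claim no improvement
in running time. It would also be interesting to go below $n\sqrt r$ with
weights or with independence queries. Our proof does not extend directly to
either case. Lemma~\ref{lem:local} relies on rank queries, and it is efficient
only because the weights $w_i$ take few distinct values.

\appendix

\section{Omitted Proofs}\label{app:proofs}

\subsection{Proofs of Lemmas in Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
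Let $g=-\ln\Ex_\mu\exp(-Y_+)\ge0$. We may assume that $u>0$. Gaussian
concentration for strongly log-concave measures (see~\cite{bobkov}) states that
$\Ex_\mu\exp(-\theta(Y-u))\le\exp(\theta^2\Lambda^2L^2/2)$ for all real
$\theta$. For $\theta\in[0,1]$ we have $Y_+\ge\theta Y$, and so
$g\ge\theta u-\theta^2\rho/2$. Taking $\theta=u/(u+\rho)$ gives
$g\ge u^2/(2(u+\rho))$. If $u\ge1$, this also implies the other bound.

For $u<1$ we use the argument behind Gr\"unbaum's inequality. Let
$G(t)=\mu(Y\ge t)$. The set $\{(p,t):Y(p)\ge t\}$ is convex, and marginals of
log-concave functions are log-concave~\cite{prekopa}. Hence $G$ is log-concave.
Since $\mu(G(Y)\le s)\le s$ for all $s\in[0,1]$, Jensen's inequality gives
$\ln G(u)\ge\Ex_\mu\ln G(Y)\ge-1$. Therefore
\[
 g\ge\Ex_\mu\bigl[1-\exp(-Y_+)\bigr]\ge\exp(-1)\bigl(1-\exp(-u)\bigr)\ge u/5. \qedhere
\]
\end{proof}

\subsection{Proofs of Lemmas in Section~\ref{sec:smoothing}}

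We prove Lemma~\ref{lem:noise} by a union bound. Fix a price vector $q$, a
union $\cX$ of cells, and an integer $0\le d\le\nu^3$, all independent of the
noise. Let $t=3n\ln n$. Let $\hat B_i$ be the greedy basis for decreasing
$w_i$, with ties broken by a fixed order of $E$. Define
\[
 a_j=\Ex\,|(\hat B_1\oplus A)\cap E_j|,\qquad
 Z=|\{(i,e)\in\cX:e\in\hat B_i\oplus A\}| .
\]
Then $\sum_ja_j\le4k$ and $\Ex Z=a(\cX)$.

\begin{claim}\label{claim:active}
With probability at least $1-2\exp(-t)$, we have
$|Z-a(\cX)|=O(n\nu^6\log n)$.
\end{claim}

\begin{proof}
We use the following inequality~\cite[Theorem 6.6]{blm}. Let $Z$ be a function
of independent variables, and let $Z_l$ be any function of all of them except
the $l$-th. With $\phi(s)=\exp(s)-s-1$, every real $\lambda$ satisfies
\[
 \lambda\Ex[Z\exp(\lambda Z)]-\Ex[\exp(\lambda Z)]\ln\Ex[\exp(\lambda Z)]
 \le\sum_l\Ex\bigl[\exp(\lambda Z)\,\phi(-\lambda(Z-Z_l))\bigr].
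\]

For $l=(i,e)$, let $Z_l$ be the value of $Z$ after moving $e$ in the ordering
of copy $i$: to the end if $e\in V\times\{1\}$, and to the front if
$e\in V\times\{2\}$. This value does not depend on $\zeta_i(e)$, and
$|Z-Z_l|\le2$ by F3. Again by F3, the basis can change only if $e$ is one of
the $k$ elements of $V\times\{1\}$ inside $\hat B_i$, or one of the $k$
elements of $V\times\{2\}$ outside it. So $\sum_l(Z-Z_l)^2\le8kR$.

We have $\phi(s)\le s^2$ for $|s|\le1$. For $0<|\lambda|\le1/2$, the inequality
therefore says that the derivative of
$\lambda^{-1}\ln\Ex\exp(\lambda(Z-\Ex Z))$ is at most $8kR$. Integrating from
$0$ gives $\ln\Ex\exp(\lambda(Z-\Ex Z))\le8kR\lambda^2$ for $|\lambda|\le1/2$.
By Markov's inequality, $|Z-\Ex Z|=O(\sqrt{kRt}+t)$ with the stated
probability. Finally, $kR\le n\nu^{12}$.
\end{proof}

\begin{claim}\label{claim:tight}
With probability at least $1-4\exp(-t)$, the number of $d$-tight pairs in $\cX$
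is $O((d+1)Z/\sigma+t)$.
\end{claim}

\begin{proof}
It suffices to bound the $d$-tight pairs with $e\notin\hat B_i$, with failure
probability $2\exp(-t)$. For the other pairs, apply the same argument to the
dual matroid, with weights $-w_i$, the reverse tie-breaking order, and
$E\setminus A$ in place of $A$. This replaces $\hat B_i$ by its complement and
preserves $Z$, the slacks, and the distribution of the $\zeta_i(e)$.

We reveal the weights in decreasing order, running through the triples
$(\theta,i,e)$ by decreasing $\theta\in\mathbb Z$, then by $i$, and then by the
tie-breaking order. If $e$ has not yet arrived in copy $i$, we perform a
\emph{trial} that reveals whether $w_i(e)=\theta$. If so, the trial succeeds
and $e$ \emph{arrives}. In each copy, the elements arrive in the greedy order.

Given the past, a trial succeeds with probability $\eta(\theta-o_e)$, where
$o_e=q(e)\pm2b$ is the deterministic part of $w_i(e)$ and
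\[
 \eta(j)=\Pr[\zeta_i(e)=j\mid\zeta_i(e)\le j]
 =\Theta\bigl(\exp(-j_+/\sigma)/\sigma\bigr).
\]
We call this probability the \emph{hazard} of the trial. Since $d\le\sigma$,
every integer $j$ satisfies
\begin{equation}\label{eq:hazard}
 \sum_{j'=j-d}^{j}\eta(j')\le O\Bigl(\frac{d+1}\sigma\Bigr)\cdot
 \min\Bigl\{1,\ \sum_{j'>j}\eta(j')\Bigr\}.
\end{equation}

Call a trial $(\theta,i,e)$ \emph{free} if $e$ is not spanned by the elements
that have already arrived in copy $i$. Call it \emph{critical} if $e$ is
spanned by those elements, but not by the elements of weight greater than
$\theta+d$. Both properties are determined before the trial. The element $e$
lies in $\hat B_i$ exactly when it arrives in a free trial. Suppose instead
that $e\notin\hat B_i$ and $(i,e)$ is $d$-tight. Then the circuit in
$\hat B_i+e$ contains another element of weight at most $w_i(e)+d$. So the
elements of weight greater than $w_i(e)+d$ do not span $e$, and $e$ arrives in
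a critical trial.

Suppose that $(i,e)$ has a critical trial, and let $\theta_0$ be the level of
its first trial that is not free. Then $e\notin\hat B_i$, all its trials above
$\theta_0$ are free, and all its critical trials have levels in
$[\theta_0-d,\theta_0]$. We apply~\eqref{eq:hazard}, using the first term of
the minimum if $e\in A$ and the second if $e\notin A$. Let $h_{\rm crit}$ be
the total hazard of the critical trials of pairs in $\cX$. Let $h_{\rm free}$
be the total hazard of the free trials of pairs in $\cX$ with $e\notin A$. At
most $Z$ pairs in $\cX$ have $e\in A\setminus\hat B_i$, so
\begin{equation}\label{eq:critical}
 h_{\rm crit}=O\Bigl(\frac{d+1}\sigma\Bigr)\cdot(Z+h_{\rm free}).
\end{equation}

Consider any class of trials in which membership is determined before the
trial. Let $S$ be its number of successes and $h$ its total hazard. A single
trial with outcome $X\in\{0,1\}$ and hazard $\eta$ satisfies
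$\Ex\exp(X-2\eta)\le1$ and $\Ex\exp(\eta/2-X)\le1$, given the past. Multiply
these bounds over a finite range of levels and apply Fatou's lemma. This gives
$\Ex\exp(S-2h)\le1$ and $\Ex\exp(h/2-S)\le1$.

At most $Z$ of the trials counted by $h_{\rm free}$ succeed. So, except with
probability $2\exp(-t)$, we have $h_{\rm free}\le2(Z+t)$, and at most
$2h_{\rm crit}+t$ critical trials in $\cX$ succeed. Together
with~\eqref{eq:critical}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
Each of the $2nR$ variables $\zeta_i(e)$ exceeds $b$ in absolute value with
probability at most $2n^{-10}$. There are at most $(2NH)^n\le n^n$ price
vectors. For each of them there are at most $2^{2NR}\le2^n$ unions of cells and
at most $n$ values of $d$. By a union bound, with probability at least $1-1/n$,
the noise is bounded by $b$ and both claims hold for all $q$, $\cX$, and $d$.

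Part~(b) follows by substituting Claim~\ref{claim:active} into
Claim~\ref{claim:tight}, since $(d+1)\nu^6/\sigma\le1$. For part~(a), any
$w_i$-maximum basis differs from $\hat B_i$ only in elements of slack zero.
By~(b), there are $O(n\nu^2)$ such pairs $(i,e)$ in total. The number of active
pairs in $\cX$ thus differs from $a(\cX)$ by
$O(n\nu^6\log n+n\nu^2)\le n\nu^7$.
\end{proof}

\end{document}
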